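\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{mainThm}{Theorem}
\newtheorem{Thm}[subsubsection]{Theorem}
\newtheorem{Lem}[subsubsection]{Lemma}
\newtheorem{Prop}[subsubsection]{Proposition}
\newtheorem{Cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}[subsubsection]{Remark}
\numberwithin{equation}{subsection}
\newcommand{\qp}{\mathbb{Q}_p}
\newcommand{\zp}{\mathbb{Z}_p}
\newcommand{\qpbr}{\breve{\mathbb{Q}}_p}
\newcommand{\zpbr}{\breve{\mathbb{Z}}_p}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\Ig}{\operatorname{Ig}}
\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Adm}{\operatorname{Adm}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
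\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}

\title{Local monodromy and local irreducibility of Igusa varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove that the irreducibility of Igusa varieties can already be seen on the formal neighbourhood of one point. For a distinguished central leaf in a Shimura variety with parahoric level, we compute the monodromy of the Igusa variety around every point of the minimal stratum. It is maximal on each $\qp$-simple factor where the leaf is non-basic. There is no condition on the prime, on the group, or on the twisted centraliser. We also determine the local monodromy up to finite index at every point in the closure of every central leaf.
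\end{abstract}
\maketitle

\section{Introduction}
Let $x$ be a supersingular point of a modular curve in characteristic $p$. Igusa \cite{Ig} proved that his $\zp^\times$-tower over the ordinary locus is totally ramified at $x$. In other words, the tower stays connected over the punctured formal disc around $x$, and its irreducibility is a consequence.

For general Shimura varieties it is this consequence that has been studied. After work of Chai--Oort \cite{CO} in the Siegel case, the components of Igusa varieties of Hodge type were determined by van Hoften--Xiao \cite{vHX} and by Kret--Shin \cite{KS}. Both proofs are global: the first uses Hecke operators and Honda--Tate theory, and the second uses the trace formula. In this paper we generalise the local theorem.

\subsection{Main results}
Let $(\mathbf G,X)$ be a Shimura datum and let $p$ be any prime. Put $G=\mathbf G_{\qp}$ (or $\mathbf G^c_{\qp}$ if the centre is not cuspidal), and let $\mathcal G$ be any parahoric model of $G$. Let $\Sh$ be the fibre over $k=\overline{\mathbb F}_p$ of a canonical integral model, in the sense of Pappas--Rapoport \cite[Conjecture 4.2.2]{PR1}, with level $\mathcal G(\zp)$ at $p$ and sufficiently small level away from $p$. Such models exist for all data of Hodge type \cite[Theorem 4.2.3]{DHKZ}, and for data of abelian type when $p>3$ \cite{DY}. We use only their defining properties.

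Let $C\subset \Sh$ be the central leaf of an element $b\in G(\qpbr)$, with twisted centraliser $J_b$. The Igusa variety $\Ig\to C$ is a pro-\'etale torsor for $H=J_b(\qp)\cap\mathcal G(\zpbr)$. For $x\in\Sh(k)$ with completed local ring $\widehat{\cO}_x$, let $\Ig_x\to C_x$ be the base change of $\Ig\to C$ to $\spec\widehat{\cO}_x$. A \emph{branch} of $C$ at $x$ is a connected component $Z$ of $C_x$. Its \emph{monodromy group} $\Pi_Z\subset H$ is the image of $\pi_1^{\text{\'et}}(Z)$.

As in \cite{vHX}, the leaf $C$ is \emph{distinguished} if $b$ can be taken to represent a $\sigma$-straight element of the admissible set. A point is \emph{minimal} if it lies in the leaf of the admissible element of length zero. Let $G^\natural$ be the product of those $\qp$-simple factors of $G^{\mathrm{sc}}$ on which $b$ is not basic. Let $H^\natural\subset H$ be the normal subgroup of elements that lift to
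\[
J_b^\natural(\qp)=\{h\in G^\natural(\qpbr): b\sigma(h)b^{-1}=h\}.
\]

\begin{mainThm}\label{Thm:A}
Let $C$ be a distinguished central leaf and let $x$ be a minimal point. Then $x$ lies in the closure of $C$, and for every branch $Z$ of $C$ at $x$ we have
\[
\Pi_Z=H^\natural .
\]
\end{mainThm}

Let $J_b'$ be the kernel of $J_b\to G^{\mathrm{ab}}$ and put $H'=H\cap J_b'(\qp)$. The main theorem of \cite{vHX} amounts to the statement that $H'$ is the monodromy group of each component of a distinguished leaf. If $G^{\mathrm{der}}$ is simply connected and $b$ is non-basic on every $\qp$-simple factor, then $H^\natural=H'$. Theorem \ref{Thm:A} then says that all of this monodromy comes from one branch at one point. Equivalently, each component of $\Ig$ is totally ramified over every point above $x$ in the normalisation of the closure of its image. We do not need the assumptions of \cite{vHX} that $p>2$, that $G$ is quasi-split and tame, that $\mathcal G$ is very special, or that $J_b^{\mathrm{der}}$ has no compact factors.

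\begin{Rem}
For the modular curve, Theorem \ref{Thm:A} is Igusa's theorem. For the Siegel modular variety with hyperspecial level, the minimal points are the superspecial points, and the theorem applies to the minimal leaf in every non-supersingular Newton stratum.
\end{Rem}

Local monodromy has been computed for one-dimensional formal groups by Gross, Chai and Strauch \cite{Gr,Ch1,St}, and for the \'etale part of a universal deformation by Tian and Lau \cite{Ti,La}. Achter--Norman \cite{AN} treat the first slope of certain deformations. For the ordinary loci of Siegel and Hilbert modular varieties, see Ekedahl \cite{Ek} and Chai \cite{Ch2}. Bhatnagar \cite{Bh} compares the images of the inertia and decomposition groups at basic points of more general Shimura varieties. These results concern a single slope or the ordinary locus, whereas Theorem \ref{Thm:A} gives the joint monodromy of all slopes for an arbitrary reductive group.

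By Theorem \ref{Thm:A}, the factors on which $b$ is basic contribute no local monodromy, so for them a global argument cannot be avoided. Taking that argument from \cite{vHX}, we recover their theorem under a weaker hypothesis.

\begin{Cor}\label{Cor:Global}
Suppose that $(\mathbf G,X)$ is of Hodge type with $\mathbf G^{\mathrm{der}}$ simply connected and $\mathbb Q$-simple, that $p>2$, that $\mathcal G$ is reductive, and that $C$ is distinguished and non-basic. Suppose that no compact factor of $J_b^{\mathrm{der}}$ comes from a $\qp$-simple factor on which $b$ is basic. Then the fibres of $\pi_0(\Ig)\to\pi_0(\Sh)$ are torsors for $H/H'=G^{\mathrm{ab}}(\zp)$.
\end{Cor}

This corollary also follows from \cite{KS}. We include it to show how the local and global statements are related.

We next allow $C$ and $x$ to be arbitrary. Let $\bE$ be an algebraic closure of $\qpbr$, and choose a Borel pair of $G_{\bE}$ for which the Newton cocharacter $\nu_b$ is dominant. Its centraliser $M=J_{b,\bE}$ has Lie algebra $\fm$. For $x$ in the closure of $C$, let $\nu_x\le\nu_b$ be the dominant Newton point of $x$, and let $\Sigma$ be the set of simple roots whose coroot occurs in $\nu_b-\nu_x$. Let $\fh$ be the Lie algebra generated by the root spaces $\fg_\alpha$ with $\pm\alpha\in\Sigma$ or $\langle\alpha,\nu_b\rangle<0$.

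\begin{mainThm}\label{Thm:B}
Let $C$ be any central leaf and let $Z$ be a branch of $C$ at any point $x\in\Sh(k)$. Then the Lie algebra of the $p$-adic Lie group $\Pi_Z$, tensored with $\bE$, is $M(\bE)$-conjugate to $\fh\cap\fm$. In particular, $\Pi_Z$ is open in $J_b'(\qp)$ if and only if every simple coroot occurs in $\nu_b-\nu_x$.
\end{mainThm}

The last condition is an analogue of the Hodge--Newton irreducibility that governs the components of local Shimura varieties, see \cite{Gl}. We do not compute $\Pi_Z$ exactly at non-minimal points. An example in Section \ref{Sec:Example} shows that Theorem \ref{Thm:A} becomes false if ``minimal'' is replaced by ``basic''.

\subsection{Strategy}
\subsubsection{Setup}
By work of Gleason and Pappas--Rapoport, points of $\spec\widehat{\cO}_x$ with values in a perfectoid ring can be constructed from elements of the loop group that are close to the Frobenius of $x$. We recall this in Section \ref{Sec:Prelim}. Both theorems then become questions about the equation $g=\gamma b\sigma(\gamma)^{-1}$ over valued fields.

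\subsubsection{Outline of the proof}
A straight element translates a line in the apartment. In Section \ref{Sec:Straight} we let it degenerate across one wall that meets this line, and then perturb it in depth $r$ of the Moy--Prasad filtration at the point of intersection. For a suitable wall, this makes any given character of depth $r$ wildly ramified. Abhyankar's lemma moves this ramification to the deepest point of a Demazure variety. The tame part is computed as for Deligne--Lusztig varieties in the work of Bonnaf\'e--Rouquier \cite{BR}. A lemma on galleries, proved in Section \ref{Sec:Group}, lets us reach every branch at every parahoric level.

In Section \ref{Sec:Lie} we bound $\Pi_Z$ from above by lifting vectors of minimal slope, in the manner of Katz \cite{Ka}. For the lower bound we show that linear forms vanishing on $\Lie\Pi_Z$ produce such vectors. This step was suggested by the role of extreme slopes in de Jong's work \cite{dJ} and in D'Addezio's parabolicity theorem \cite{DA}, although neither result is used. The main theorems are deduced in Section \ref{Sec:Main}.

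\section{Igusa varieties near a point}\label{Sec:Prelim}
In this section we fix notation and recall how to construct points of $\spec\widehat{\cO}_x$.

\subsection{Central leaves and Igusa varieties}\label{Sec:Leaves}
For a perfect $k$-algebra $A$ and a smooth affine group scheme $\mathcal P$ over $\zpbr$, put $LG(A)=G(W(A)[1/p])$ and $L^+\mathcal P(A)=\mathcal P(W(A))$. Let $S\subset G$ be a maximal $\qpbr$-split torus defined over $\qp$, with centraliser $T$. We choose $S$ and a $\sigma$-stable alcove $\mathbf a$ in its apartment so that the Iwahori group $I\subset LG$ of $\mathbf a$ lies in $\cK=L^+\mathcal G$. The flag variety $LG/I$ is ind-projective \cite{BS}. We write $\dot w$ for a representative of an element $w$ of the Iwahori--Weyl group $\widetilde W$.

The perfection of $\Sh$ carries a Witt vector $\mathcal G$-shtuka \cite[Sections 2.3--2.4]{PR1}. Over a perfect ring $A$ on which the underlying torsor is trivial, this is an element $g\in LG(A)$ up to $\sigma$-conjugation by $\cK(A)$. At geometric points it lies in $\cK\Adm\cK$, where $\Adm\subset\widetilde W$ is the admissible set. The set $\Adm$ is closed under going down in the Bruhat order and has a unique element $\tau$ of length zero. For $x\in\Sh(k)$ we choose a representative $b_x\in G(\qpbr)$ of the shtuka at $x$.

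If a $G$-isocrystal over a perfect scheme has all geometric fibres isomorphic to $b$, then its isomorphisms with $b$ form a pro-\'etale $J_b(\qp)$-torsor \cite[Theorem I.2.1]{FS}. Over the Newton stratum of $b$, the isomorphisms of shtukas form a closed subscheme $\Ig$ of this torsor, and $\Ig$ is an $H$-torsor over the perfection of $C$; compare \cite{HK}. We identify the \'etale sites of a scheme and of its perfection. If a point over a perfect field $K$ is given by $g=\gamma b\sigma(\gamma)^{-1}$ with $\gamma\in\cK(\overline K)$, then its monodromy representation is $s\mapsto\gamma^{-1}s(\gamma)$.

By the definition of a canonical model and \cite[Proposition 18.4.1]{SW}, the ring $\widehat{\cO}_x$ together with its shtuka depends only on the shtuka at $x$. The completed local rings of the reduced scheme $C$ at its closed points are therefore isomorphic to each other. Hence $C$ is smooth and its branches are regular.

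\subsection{The formal neighbourhood}
Let $(A,A^+)$ be a perfectoid Tate pair over $k$. Two points with values in $W(A^+)$, or in $W(A^+)[1/p]$, are called \emph{close} if they are congruent modulo $[\varpi]$ for some pseudo-uniformiser $\varpi$. Let $\mathcal T_x(A)$ be the set of $g\in LG(A^+)$ that are close to $b_x$ and lie in $\cK\Adm\cK$ at all geometric points.

\begin{Prop}[Gleason, Pappas--Rapoport]\label{Prop:Versal}
Every $g\in\mathcal T_x(A)$ determines a continuous homomorphism $\widehat{\cO}_x\to A^+$, and an isomorphism between the induced shtuka over $\spec A$ and the shtuka given by $g$. Both are functorial in $(A,A^+)$. If $A$ is an algebraically closed field and $A^+$ is its ring of integers, then every continuous $k$-homomorphism $\widehat{\cO}_x\to A^+$ arises in this way.
\end{Prop}
\begin{proof}
By definition, the completion of a canonical model at $x$ is the completion of the integral local Shimura variety of $b_x$ at its base point, compatibly with shtukas. The latter is a quotient of the functor $\mathcal T_x$ in characteristic $p$, by the v-sheaf local model diagram of \cite[Theorem 3]{Gl} and \cite[Section 3.6]{PR2}. A geometric point lifts to $\mathcal T_x$ because its framed shtuka extends to a trivial torsor over $W(A^+)$, by \cite{An}.
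\end{proof}

\subsubsection{}\label{Sec:Generic}
By a \emph{valued field} we mean a perfect field $K\supset k$ that is complete for a non-trivial real valuation $\val$ with residue field $k$. Its ring of integers $\cO_K$ is strictly henselian.

Let $\mathcal P$ be a smooth affine group scheme over $\zpbr$, with a choice of formal coordinates at the identity. Any point of $\mathcal P(W_m(\cO_K))$ lifts to a point of $L^+\mathcal P(\cO_K)$ that is close to a prescribed lift $e_0\in L^+\mathcal P(k)$ of its reduction. To see this, translate by $e_0$ and lift each coordinate to a finite sum $\sum_{l<m}p^l[a_l]$.

All points close to the identity fit into one irreducible family. For a perfect domain $B$ over $k$, let $A_B^+$ be the $z$-adic completion of $B[z^{1/p^\infty},X_{il}^{1/p^\infty}]$, where $i$ runs over the coordinates and $l\ge0$. Then $A_B=A_B^+[1/z]$ is a perfectoid domain. Let $\varepsilon\in L^+\mathcal P(A_B^+)$ be the point with coordinates $[z]\sum_lp^l[X_{il}]$. Every point of $L^+\mathcal P(\cO_K)$ close to $1$ is the image of $\varepsilon$ under a continuous map $A_B^+\to\cO_K$, which can be chosen to extend any given $B\to k$.

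\subsection{Artin--Schreier equations}
Let $K_0$ be $k$ or a valued field. Give variables $x_1,\dots,x_q$ valuations that are $\mathbb Q$-linearly independent modulo $\mathbb Q\val(K_0^\times)$. The completion $K$ of $K_0[x_1^{\pm1/p^\infty},\dots,x_q^{\pm1/p^\infty}]$ is then a valued field. We call it a \emph{monomial field} over $K_0$.

\begin{Lem}\label{Lem:AS}
Suppose that $\varphi\in K$ has a term $\alpha x^e$ of negative valuation with $e\ne0$, and no other term with exponent in $p^{\mathbb Z}e$. Then $Y^p-Y=\varphi$ has no solution in $K$.
\end{Lem}
\begin{proof}
Let $Y_i$ be the term of a solution with exponent $p^ie$. Then $Y_i=Y_{i-1}^p$ for $i\neq0$, and $Y_i\to0$ as $|i|\to\infty$. Hence $Y_{-1}=0$ and $\val Y_0>0$. This contradicts $\alpha x^e=Y_{-1}^p-Y_0$.
\end{proof}

\section{Monodromy of straight elements}\label{Sec:Straight}
\textbf{In this section $G$ is semisimple and simply connected, and $w$ is a $\sigma$-straight element whose Newton point is non-trivial on every $\qp$-simple factor.} No Shimura datum is involved.

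Put $F=\Ad(\dot w)\circ\sigma$ and $H=I(k)^F$. The map $I\to I\dot wI$ given by $\gamma\mapsto\gamma\dot w\sigma(\gamma)^{-1}$ is surjective on geometric points, see \cite[Proposition 4.5]{He2} and \cite[Theorem 5.1]{HR}. It is therefore a pro-\'etale $H$-torsor. Choose a reduced expression $w=s_1\cdots s_n$, let $P_j\supset I$ be the parahoric group of type $s_j$, and put
\[
\cD=P_1\times\dots\times P_n,\qquad \cD^\circ=(P_1\setminus I)\times\dots\times(P_n\setminus I).
\]
We pull the torsor back to $\cD^\circ$ along the product map. Apply Section \ref{Sec:Generic} to the group $\cD$, and let $\mathcal U\subset\spec A_k$ be the inverse image of $\cD^\circ$ under $\varepsilon$. It is an irreducible scheme. The goal of this section is the following result.

\begin{Thm}\label{Thm:Demazure}
The monodromy group of the $H$-torsor on $\mathcal U$ is $H$.
\end{Thm}

\subsection{The axis}
For a non-divisible root $a$ of $S$ over $\qpbr$, the root groups $U_{\pm a}$ generate a restriction of scalars $G_a$ of $\mathrm{SL}_2$ or $\mathrm{SU}_3$. We realise $G_a$ by matrices over a finite extension $E_a$ of $\qpbr$, with $U_a$ upper triangular. The top left entry identifies $T_a=T\cap G_a$ with $\operatorname{Res}_{E_a/\qpbr}\mathbb G_m$, and $T$ is the product of the $T_a$ for $a$ simple.

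In particular $T$ is an induced torus. So the Moy--Prasad groups $G_{y,r}\subset LG$ satisfy the usual commutator relations and Iwahori decompositions without any tameness assumption \cite[Chapters 7 and 13]{KP}. The quotients $\ft_r=T_r/T_{r+}$ for $r>0$ are perfections of vector spaces, with linear subspaces $\ft_{a,r}=T_{a,r}/T_{a,r+}$. The reductive quotient $\overline S$ of $I$ has cocharacter lattice $X_*(S)$. The reductive quotient at a general point of a wall has semisimple rank one, and we call its coroots the \emph{coroots of the wall}.

The automorphism $F$ acts on the apartment, with linear part $f$ of finite order. Some power $F^N$ is the translation by a vector $N\nu$, where $\nu$ is the Newton point up to sign. Since $f\nu=\nu$, the vector $\nu$ is non-zero on every irreducible component of the root system. Call a wall \emph{transverse} if it is not parallel to $\nu$.

Concatenate the $F$-translates of the gallery $\mathbf a,s_1\mathbf a,\dots,w\mathbf a=F\mathbf a$. Straightness means that the resulting infinite gallery crosses no wall twice. It is stable under translation by $N\nu$, so it crosses exactly the transverse walls.

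\begin{Lem}\label{Lem:Span}
The coroots of the transverse walls generate $X_*(S)$. For $r>0$, the subspaces $\ft_{a,r}$ with $\langle a,\nu\rangle>0$ span $\ft_r$.
\end{Lem}
\begin{proof}
Both spans are stable under the affine Weyl group. Indeed, the reflection in a wall parallel to $\nu$ permutes the generators. The reflection in a transverse wall changes any element by a multiple of the coroot, respectively by an element of $\ft_{a,r}$. Every wall is conjugate to a transverse one, so the spans contain all coroots of walls, respectively all $\ft_{a,r}$. Now use that $T$ is the product of the $T_a$ for $a$ simple. For each such $a$, the lattice $X_*(S\cap T_a)$ is generated by the coroot of the non-multipliable root among $a$ and $2a$, and this is the coroot of a wall.
\end{proof}

Remove the walls parallel to $\nu$ from the apartment, and consider the component containing $\mathbf a$. It is convex and stable under the map $y\mapsto Fy-\nu$, which has finite order. So it contains a line $\ell$ on which $F$ acts as translation by $\nu$.

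Let $M$ be the centraliser of $\nu$, and let $U^\pm$ be generated by the $U_a$ with $\pm\langle a,\nu\rangle>0$. For $y\in\ell$, the group $M_r=LM\cap G_{y,r}$ is $F$-stable and independent of $y$, and $M_0=LM\cap I$. Moreover
\begin{equation}\label{Eq:Contract}
F(U^-_{y,r})\subset U^-_{y,r+},\qquad F^{-1}(U^+_{y,r})\subset U^+_{y,r+}.
\end{equation}
The fixed points of $F$ lie in $M$, so $H$ is filtered by the normal subgroups $H_r=M_r^F$. Put $\fm_r=M_r/M_{r+}$. By Lang's theorem, $H/H_{0+}=\overline S{}^F$ and $H_r/H_{r+}=\fm_r^F$. For $r>0$, the decomposition $G_{y,r}=U^-_{y,r}M_rU^+_{y,r}$ gives a homomorphism $\operatorname{pr}:G_{y,r}\to\fm_r$.

\begin{Lem}\label{Lem:Lang}
Let $y\in\ell$ and $r\ge0$, and take points over an algebraically closed field. Suppose that $u\in u^-\,\theta F(\theta)^{-1}\,u^+\,G_{y,r+}$ with $u^\pm\in U^\pm_{y,r}$ and $\theta\in M_r$. Then $u=\delta F(\delta)^{-1}$ for some $\delta\in u^-\theta\, G_{y,r+}$.
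\end{Lem}
\begin{proof}
Put $\delta_0=u^-F^{-1}(u^+)^{-1}\theta$. By \eqref{Eq:Contract} we have $\delta_0\in u^-\theta G_{y,r+}$ and $\delta_0^{-1}uF(\delta_0)\in G_{y,r+}$. In positive depth every element has the assumed form, by Lang's theorem. So we can repeat the construction at the following jumps of the filtration and pass to the limit.
\end{proof}

\subsection{Wild ramification}
\begin{Prop}\label{Prop:Wild}
Let $r>0$ and let $\chi:H_r/H_{r+}\to\mathbb F_p$ be a non-trivial character. Then there is a valued field $K$ and a point of $\cD(\cO_K)\cap\cD^\circ(K)$ whose monodromy group lies in $H_r$ and is not killed by $\chi$.
\end{Prop}
\begin{proof}
The pushout along $\chi$ of the Lang isogeny $1-F$ of $\fm_r$ is a connected extension of a vector group by $\mathbb F_p$. It is therefore the cover $Y^p-Y=\xi$ for a non-zero linear form $\xi$ on $\fm_r$. The space $\fm_r$ is the direct sum of $\ft_r$ and of lines $\fm_{r,c}$, on which $\overline S$ acts through roots $c$ of $M$.

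\textbf{Step 1: Degenerating across a wall.} Let $K_0$ be the completed algebraic closure of $k((t))$, with $\val t=1$. Let $a$ be a non-divisible root with $\langle a,\nu\rangle>0$, and let $1\ne n_0\in U_{-a}(\qpbr)$. Both will be specified in Step 3. The fixed half-apartment of $n_0$ is bounded by a transverse wall, which meets $\ell$ in a point $y$.

The image of $n_0$ in the reductive quotient $\overline G_y$ is a non-trivial element of the root group of $-\beta$, for some $\beta\in\{a,2a\}$. Choose the associated homomorphism $\mathrm{SL}_2\to\overline G_y$ so that this element has lower left entry $1$. Put $n^-=a^\vee([t])\,n_0\,a^\vee([t])^{-1}$ and $e=\langle\beta,a^\vee\rangle>0$. The identity
\[
\begin{pmatrix}1&0\\t^{-e}&1\end{pmatrix}
\begin{pmatrix}t^e&0\\0&t^{-e}\end{pmatrix}
\begin{pmatrix}1&-t^{-e}\\0&1\end{pmatrix}
=\begin{pmatrix}t^e&-1\\1&0\end{pmatrix}
\]
defines a point of $\overline G_y(\cO_{K_0})$, and the first factor is the image of $n^-$. Lift this point to $h\in G_{y,0}(\cO_{K_0})$. By Lemma \ref{Lem:Lang}, over $K_0$ we have
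\[
h=\gamma F(\gamma)^{-1},\qquad\gamma\in n^-[\theta]\,G_{y,0+},
\]
where $\theta\in\overline S(K_0)$ satisfies $\theta F(\theta)^{-1}=\beta^\vee(t^e)$. In particular $\val(\theta^{-1})=e(pf-1)^{-1}\beta^\vee$ in $X_*(S)_{\mathbb Q}$.

\textbf{Step 2: Perturbing in depth $r$.} Let $K$ be a monomial field over $K_0$ in one variable $z$, with $\val z>0$ small, and let $u\in G_{y,r}(\cO_K)$. Write $\gamma^{-1}u\gamma=\delta F(\delta)^{-1}$ with $\delta\in G_{y,r}(\overline K)$, as in Lemma \ref{Lem:Lang}. Then
\[
uh\dot w=(\gamma\delta)\,\dot w\,\sigma(\gamma\delta)^{-1}.
\]
The monodromy representation $\rho(s)=\delta^{-1}s(\delta)$ takes values in $H_r$. By Lemma \ref{Lem:Lang} we have $(1-F)\operatorname{pr}(\delta)=\operatorname{pr}(\gamma^{-1}u\gamma)$. Hence $\chi\circ\rho$ is the character of the equation
\begin{equation}\label{Eq:AS}
Y^p-Y=\xi\bigl(\Ad(\theta^{-1})\operatorname{pr}((n^-)^{-1}u\,n^-)\bigr).
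\end{equation}

\textbf{Step 3: Choosing the wall.} We arrange that the right-hand side of \eqref{Eq:AS} is $\alpha z$, with $\alpha\in K_0$ of negative valuation. If $\val z<-\val\alpha$, then $\chi\circ\rho$ is non-trivial by Lemma \ref{Lem:AS}.

Suppose first that $\xi$ is non-zero on a line $\fm_{r,c}$. Let $\eta$ be the sum of the $a^\vee$ over all non-divisible $a$ with $\langle a,\nu\rangle>0$. It is fixed by $f$ and by the reflection in $c$, so
\[
\sum_a\langle c,(pf-1)^{-1}a^\vee\rangle=\frac{\langle c,\eta\rangle}{p-1}=0.
\]
These $a^\vee$ span $X_*(S)_{\mathbb Q}$ by Lemma \ref{Lem:Span}, so some summand is negative. Choose the corresponding $a$ and any $n_0$, and let $u\in M_r(\cO_K)$ lift $z$ times a basis vector of $\fm_{r,c}$. Conjugation by $n^-$ changes $u$ by an element of $U^-$. So $\alpha$ is a non-zero constant times $c(\theta^{-1})$, which has negative valuation.

Otherwise, Lemma \ref{Lem:Span} gives a root $a$ with $\langle a,\nu\rangle>0$ such that $\xi$ is non-zero on $\ft_{a,r}$. Then $r$ is the $p$-adic valuation of an element of $E_a$. Choose $d'\in E_a^\times$, of trace zero in the unitary case. The bottom left entries of elements of $U_{-a}(\qpbr)$ take all valuations of $E_a^\times$ (for $\mathrm{SU}_3$, see \cite[4.2.21]{BT}). So we can choose $n_0$, with bottom left entry $d$, such that $dd'$ has valuation $r$.

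Let $u$ be the unipotent matrix whose only non-zero off-diagonal entry is $[z]d'$ in the top right corner. Since $y$ lies on the wall of $n_0$, the depth of this matrix at $y$ is the valuation of $dd'$. Thus $u\in G_{y,r}(\cO_K)$. The top left entry of $(n^-)^{-1}un^-$ is $1+[t^{-e'}z]dd'$, with $e'=2$ for $\mathrm{SL}_2$ and $e'=4$ for $\mathrm{SU}_3$. So its image under $\operatorname{pr}$ is $t^{-e'}z$ times a basis vector of $\ft_{a,r}$, and $\val\alpha=-e'$.

\textbf{Step 4: Returning to $\cD$.} Since $H_r\subset I$, the point $\gamma\delta I$ of $LG/I$ is defined over $K$. By ind-projectivity it equals $\kappa I$ for some $\kappa\in LG(\cO_K)$. Then $g=\kappa^{-1}uh\dot w\,\sigma(\kappa)$ lies in $LG(\cO_K)$. It is $\sigma$-conjugate to $\dot w$ by $\kappa^{-1}\gamma\delta\in I(\overline K)$, so its monodromy representation is still $\rho$. The Demazure variety $P_1\times^I\dots\times^IP_n/I$ is proper and contains the Schubert cell of $w$ as an open subset. Hence $g$ is the product of a point of $\cD(\cO_K)\cap\cD^\circ(K)$.
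\end{proof}

\subsection{The proof of Theorem \ref{Thm:Demazure}}
Let $\Pi\subset H$ be the monodromy group on $\mathcal U$. It contains a conjugate of the monodromy group of every point of $\cD(\cO_K)\cap\cD^\circ(K)$ that is close to $1$.

Each finite quotient of our torsor descends to a truncation $\cD_m^\circ\subset\cD_m$, where $\cD_m$ is the Greenberg realisation modulo $p^m$. This is a smooth variety. The complement of $\cD_m^\circ$ is a strict normal crossings divisor with $n$ irreducible components, all passing through $1$. Choose local coordinates $x_1,\dots,x_q$ at $1$ such that $x_1,\dots,x_n$ define these components. Positive and linearly independent values for the $\val x_i$ give a monomial field $K$ over $k$ and a point of $\cD_m(\cO_K)$. It lifts to a point of $\cD(\cO_K)$ close to $1$, which we call a \emph{monomial point}.

\textbf{Step 1: The group $\Pi$ surjects onto $\overline S{}^F$.} Let $\pi:I\to\overline S$ be the projection, and define $\vartheta:I\dot wI\to\overline S$ by $\vartheta(i\dot wi')=\pi(i)\cdot w\pi(i')$. The $\overline S{}^F$-torsor is given by the equation $\theta F(\theta)^{-1}=\vartheta$. Let $\beta_j^\vee$ be a coroot of the wall between $s_1\cdots s_{j-1}\mathbf a$ and $s_1\cdots s_j\mathbf a$. The Bruhat decomposition of $\mathrm{SL}_2$, applied in each $P_j$, shows that $\vartheta$ equals $\prod_j\beta_j^\vee(x_j)^{\pm1}$ up to a map to $\overline S$ that is regular at $1$.

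By Kummer theory, the monodromy of a monomial point in $\overline S{}^F\cong X_*(S)/(1-pf)X_*(S)$ is therefore generated by the $\beta_j^\vee$. On this finite group $f$ is the inverse of $p$, so the monodromy contains all $f^i\beta_j^\vee$. These are, up to sign, the coroots of all transverse walls, and we conclude by Lemma \ref{Lem:Span}.

\textbf{Step 2: A tame quotient.} Suppose that $\Pi\ne H$. By Step 1, $\Pi\cap H_{0+}$ is a proper subgroup of the pro-$p$ group $H_{0+}$. Its product with the Frattini subgroup of $H_{0+}$ and with a sufficiently deep $H_r$ is then still proper. This product is normalised by $H_{0+}$ and by $\Pi$, hence by $H$. Let $\Gamma$ be the quotient of $H$ by it. Then $\Gamma$ is an extension of $\overline S{}^F$ by a finite $\mathbb F_p$-vector space $V\neq0$, and the image of $\Pi$ in $\Gamma$ has order prime to $p$.

Let $e$ be the order of $\overline S{}^F$, and put $R=k[[x_1^{1/e},\dots,x_n^{1/e},x_{n+1},\dots,x_q]]$. Over $R[1/x_1\cdots x_n]$ the $\Gamma$-torsor reduces to a $V$-torsor, given by equations $Y^p-Y=\varphi$. Modifying each $\varphi$ by an element of the form $\psi^p-\psi$, we may assume that each of its monomials has a negative exponent and is not a $p$-th power. If some $\varphi$ is non-zero, choose the $\val x_i$ so that one of its monomials has negative valuation. By Lemma \ref{Lem:AS}, the monodromy of this monomial point in $\Gamma$ has order divisible by $p$, which is impossible.

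So the $\Gamma$-torsor is trivial over $R[1/x_1\cdots x_n]$. It is therefore tamely ramified along each of the $n$ boundary components. By Abhyankar's lemma \cite[XIII, Section 5]{SGA}, its monodromy on the strict henselisation of $\cD_m$ at \emph{any} point has order prime to $p$.

\textbf{Step 3: The contradiction.} Let $r>0$ be maximal such that $H_r$ has non-trivial image in $\Gamma$, and let $\chi$ be a non-trivial character of this image. Proposition \ref{Prop:Wild} gives a point of $\cD(\cO_K)\cap\cD^\circ(K)$ whose monodromy in $\Gamma$ is a non-trivial $p$-group. Since $\cO_K$ is strictly henselian, this contradicts Step 2. \qed

\section{Group theory}\label{Sec:Group}
We return to an arbitrary group $G$, and prove one lemma for each of the main theorems.

\subsection{Galleries}
Put $\sigma'=\Ad(\dot\tau)\circ\sigma$; it preserves $I$. For a word $\mathbf s=(s_1,\dots,s_m)$ in the simple affine reflections, let $X_{\mathbf s}$ be the perfect projective scheme of sequences $(\mathbf b_0,\dots,\mathbf b_m)$ in $LG/I$ such that
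\[
\mathbf b_0\in\cK/I,\qquad\mathbf b_m=\sigma'(\mathbf b_0),
\]
and such that $\mathbf b_{j-1}$ and $\mathbf b_j$ are in relative position $1$ or $s_j$.

\begin{Lem}\label{Lem:Gallery}
Every connected component of $X_{\mathbf s}$ contains a constant sequence.
\end{Lem}
\begin{proof}
Let $X^\circ_{\mathbf s}$ be the open subset where all relative positions are $s_j$. Then $X_{\mathbf s}$ is stratified by the schemes $X^\circ_{\mathbf s'}$ for the subwords $\mathbf s'$. A shortest subword whose stratum meets a given component meets it in a closed subset. It thus suffices to show that $X^\circ_{\mathbf s}$ has no proper connected component when $\mathbf s$ is non-empty.

Let $\mathbb J$ be the set of simple reflections of $\cK$. Braid moves do not change $X_{\mathbf s}^\circ$. Neither does the rotation $\mathbf s\mapsto(s_2,\dots,s_m,\sigma's_1)$ when $s_1\in\mathbb J$: the isomorphism sends a sequence to $(\mathbf b_1,\dots,\mathbf b_m,\sigma'\mathbf b_1)$. A non-reduced word acquires two equal adjacent letters after braid moves. So by He's theorem on partial conjugation \cite[Proposition 3.4]{He1}, these moves and their inverses lead to one of two cases.

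In the first case two adjacent letters are equal. Varying the point between them shows that every point of $X_{\mathbf s}^\circ$ lies on a closed curve isomorphic to $\mathbb A^1$ or $\mathbb G_m$.

In the second case $\mathbf s$ is reduced and $s_1\cdots s_m\tau=uv$, where $v$ is minimal in $W_{\mathbb J}v$ and $u\in W_{\mathbb J'}$ for a subset $\mathbb J'\subset\mathbb J$ that is stable under $\Ad(v)\circ\sigma$. By Lang's theorem, every element of $I\dot u\dot vI$ is $\cK$-$\sigma$-conjugate to an element of $I\dot vI$. If $X^\circ_{\mathbf s}$ is non-empty, then the same holds for $\dot\tau$. The $\cK$-$\sigma$-conjugates of the cells of distinct minimal coset representatives are disjoint \cite[Theorem 6.1]{HR}, so $v=\tau$. Thus $X^\circ_{\mathbf s}$ is a disjoint union of classical Deligne--Lusztig varieties for $u\ne1$. These are quasi-affine of pure positive dimension \cite{Ha}.
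\end{proof}

\subsection{The group attached to two Newton points}\label{Sec:Q}
We use the notation of Theorem \ref{Thm:B} and work over $\bE$. Let $U$ be the unipotent group whose roots are those with $\langle\alpha,\nu_b\rangle<0$, and let $\fu$ be its Lie algebra. Let $\Delta_0$ be the set of simple roots $\alpha\notin\Sigma$ with $\langle\alpha,\nu_x\rangle=0$. Such a root satisfies
\[
0\le\langle\alpha,\nu_b\rangle=\langle\alpha,\nu_b-\nu_x\rangle\le0,
\]
so $\Delta_0$ is orthogonal to $\nu_b$ and to $\Sigma$. Let $Q=M_QU_Q$ be the parabolic subgroup containing all negative roots whose Levi factor has simple roots $\Sigma\sqcup\Delta_0$. Let $M_\Sigma\subset M_Q$ be the semisimple normal subgroup attached to $\Sigma$, and put $Q'=M_\Sigma U_Q$. This group contains $U$. It has no non-trivial characters, so by Chevalley's theorem it is the stabiliser of a vector in some representation.

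\begin{Lem}\label{Lem:Q}\leavevmode
\begin{enumerate}
\item We have $\Lie Q'=\fh$, and no proper ideal of $\fh$ contains $\fu$.
\item If $V$ is an irreducible representation of $G_{\bE}$ and $s$ is the lowest weight of $\nu_b$ on $V$, then $V^{Q'}$ is the subspace on which $\nu_x$ has weight $s$.
\item A conjugate of $Q'$ that contains $U$ is $M(\bE)$-conjugate to $Q'$.
\end{enumerate}
\end{Lem}
\begin{proof}
(1) It suffices to show that the $M_\Sigma$-conjugates of $\fu$ generate $\Lie Q'$. They generate an $M_Q$-stable subalgebra. By positive definiteness, every connected component of $\Sigma$ contains a root that is positive on $\nu_b-\nu_x$, hence on $\nu_b$. So the subalgebra contains $\Lie M_\Sigma$.

The algebra $\Lie U_Q$ is generated by the irreducible $M_Q$-modules with highest weights $-\alpha$, for the simple roots $\alpha\notin\Sigma\cup\Delta_0$. Each of these modules meets $\fu$. This is clear if $\langle\alpha,\nu_b\rangle>0$. Otherwise $\langle\alpha,\nu_b-\nu_x\rangle<0$, so $\alpha$ is adjacent to a component $\Sigma'$ of $\Sigma$. The root $-\alpha-\sum_{\beta\in\Sigma'}\beta$ then occurs in the module and in $\fu$.

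(2) Let $\lambda$ be the lowest weight of $V$. Then $s\le\langle\lambda,\nu_x\rangle$, with equality if and only if $\lambda$ is orthogonal to the coroots of $\Sigma$. This in turn holds if and only if $M_\Sigma$ acts trivially on the irreducible $M_Q$-module $V^{U_Q}$. If it fails, both spaces vanish. If it holds, both are the sum of the weight spaces for $\lambda+\mathbb N\Delta_0$.

(3) Let $Q_1\supset U$ be the corresponding conjugate of $Q$. The group $MU\cap Q_1=(MU\cap Q_1)U$ is parabolic, so it contains a Borel subgroup of $MU$. After conjugating by $M(\bE)$ we may assume that this is the negative Borel subgroup. Then $Q_1=Q$, and the claim follows because $Q'$ is normal in $Q$ and $Q$ is its own normaliser.
\end{proof}

\section{The Lie algebra of the monodromy group}\label{Sec:Lie}
Let $C$, $x$ and $Z$ be as in Theorem \ref{Thm:B}. Fix a connected component $\widetilde Z$ of $\Ig_x$ above $Z$. Let $\Pi=\Pi_Z$ be its stabiliser, and put $\fa=\Lie\Pi\subset\Lie J_b$. For a representation $V$ of $G$ over $\qp$, we regard $\breve V=V\otimes\qpbr$ as an isocrystal with Frobenius $b\sigma$. The parts of $\breve\fg$ of negative slope and of slope zero become $\fu$ and $\fm$ over $\bE$, and we denote them by the same letters.

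\subsection{Vectors of minimal slope}
Let $B$ be a perfect local domain over $k$ with residue field $k$, complete for a finitely generated ideal whose radical is the maximal ideal. Let $\Omega$ be an algebraic closure of its fraction field. Suppose that $g\in LG(B)$ reduces to $b_x$, and that $g=\gamma b\sigma(\gamma)^{-1}$ with $\gamma\in\cK(\Omega)$. Put
\[
V^\flat=\{v\in\breve V:\ \fu v=0\text{ and }\gamma v\in V\otimes W(B)[1/p]\}.
\]

\begin{Lem}\label{Lem:Rigid}
There is an $M(\bE)$-conjugate $Q'_\gamma$ of $Q'$ whose space of invariants in $V_{\bE}$ is $V^\flat\otimes\bE$, for every $V$.
\end{Lem}
\begin{proof}
Suppose first that $V$ is irreducible, and let $s$ be the smallest slope of $\breve V$. The conjugacy class of $\nu_b$ is defined over $\qp$, so $s$ is the lowest weight of $\nu_b$ on each constituent of $V_{\bE}$. Hence the vectors killed by $\fu$ are those of slope $s$.

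Choose $N\geq 1$ with $Ns\in\mathbb Z$, and let $\Phi=p^{-Ns}(g\sigma)^N$ act on $V\otimes W(B)[1/p]$. The matrices of the powers of $\Phi$ have bounded denominators, since this holds over $\Omega$. So if $u$ reduces to zero over $k$, then $\Phi^ju\to0$ in the weak topology. Consequently every fixed vector $u_0$ of the special fibre has a unique fixed lift, namely $\lim_j\Phi^ju_0$. By the Dieudonn\'e--Manin theorem, the fixed vectors over $\Omega$ have the form $\gamma v$ with $v\in\breve V$ of slope $s$. Thus reducing $\gamma v$ identifies $V^\flat$ with the part of slope $s$ for $b_x\sigma$.

By Lemma \ref{Lem:Q}(2), this part is the space of invariants of a conjugate $Q'_x$ of $Q'$ that does not depend on $V$. Inverting the reduction maps gives injections $\iota_V:V_{\bE}^{Q'_x}\to V_{\bE}$ for all $V$, with image $V^\flat\otimes\bE$. They are functorial and compatible with tensor products. So they define an $\bE$-point of $\spec\cO(G_{\bE}/Q'_x)$, which sends the matrix coefficient of $(v^*,v)$ to $\langle v^*,\iota_Vv\rangle$.

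The quasi-affine variety $G_{\bE}/Q'_x$ is open in this spectrum. Our point lies in it, because by injectivity it kills no non-zero $G$-stable ideal. Hence all $\iota_V$ are given by one element $h\in G(\bE)$. The group $Q'_\gamma=hQ'_xh^{-1}$ has the required invariants. It is the stabiliser of a vector, which is fixed by $U$, so it contains $U$. Now apply Lemma \ref{Lem:Q}(3).
\end{proof}

\begin{Cor}\label{Cor:Upper}
The group $\Pi$ is contained in an $M(\bE)$-conjugate of $Q'$.
\end{Cor}
\begin{proof}
Let $R$ be the normalisation of the closure of $Z$; it is a complete local domain. Let $B$ be the completion of $R^{\mathrm{perf}}$ at the maximal ideal of $R$. By the Izumi--Rees theorem \cite{Re}, a divisorial valuation centred at the maximal ideal is bounded above and below by positive multiples of the order function. It therefore defines the adic topology on $R^{\mathrm{perf}}$, and $B$ embeds in a complete field. In particular $B$ is a domain.

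The same argument applies to the normalisation of $R$ in a finite Galois extension, and gives a domain $B'\supset B$. The Galois group acts faithfully on $B'$ and trivially on $B$. Hence the absolute Galois group of $\operatorname{Frac}B$ surjects onto $\Pi$.

Apply Lemma \ref{Lem:Rigid} to the shtuka over $B$, with $\gamma$ given by a point of $\widetilde Z$. For $v\in V^\flat$ the vector $\gamma v$ is Galois invariant. So $\Pi$ fixes $V^\flat$ for all $V$, and $\Pi\subset Q'_\gamma$.
\end{proof}

\subsection{Hahn series}
Let $\bK=k((t^{\mathbb R}))$ be the field of Hahn series and let $\cO$ be its ring of integers. This is an algebraically closed valued field. Put $\bL=W(\bK)[1/p]$. By uniqueness of flat lifts, $W_m(\bK)$ is the ring of Hahn series $\sum a_e[t^e]$ with $a_e\in W_m(k)$, and $W_m(\cO)$ consists of those with non-negative exponents. We call a vector of $V\otimes\bL$ \emph{integral} if its coordinates lie in $W(\cO)[1/p]$. This is a $p$-adically closed condition. We call a subspace \emph{rational} if it is defined over $\operatorname{Frac}W(\cO)$.

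Let $\mathcal S$ be the set of pairs $(g,\gamma)$, with $g\in\mathcal T_x(\bK)$ and $\gamma\in\cK(\bK)$, such that $g=\gamma b\sigma(\gamma)^{-1}$ and the resulting point of $\Ig_x$ lies in $\widetilde Z$. It is non-empty by Proposition \ref{Prop:Versal}, because there is a local map $\widehat{\cO}_x\to k[[t]]$ whose generic point lies in $Z$.

\begin{Lem}\label{Lem:Line}
Let $(g,\gamma)\in\mathcal S$, and let $v\in\breve V$ span a sub-isocrystal. If the line through $\gamma v$ is rational, then $\gamma v$ is integral.
\end{Lem}
\begin{proof}
Let $h_m\ge0$ be the largest pole order of a coordinate of $\gamma v$ modulo $p^m$. The vector $\sigma(\gamma v)$ is a $\qpbr$-multiple of $g^{-1}\gamma v$, so $ph_m\le h_{m+c}$ for some constant $c$. Hence the $h_m$ either all vanish or grow exponentially. We show that they grow at most linearly.

Write $\gamma v=\varphi u$, with $u$ defined over $\operatorname{Frac}W(\cO)$ and $\varphi\in1+pW(\bK)$. Then $a=\sigma(\varphi)/\varphi$ lies in $\operatorname{Frac}W(\cO)$. For $D>0$, let $W^D$ be the ring of all $\sum_{i\ge0}p^i[x_i]$ with $\val x_i\ge-Di$. By expanding a geometric series, every non-zero element of $\operatorname{Frac}W(\cO)$ is $p^j[x]$ times an element of some $W^D$ that is congruent to $1$ modulo $p$. So the pole orders of $u$ grow at most linearly, and $a\in W^D$ for some $D$.

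It remains to show that $\varphi\in W^{D/p}$. Suppose inductively that $\varphi\equiv\varphi_0+p^i[x]$ modulo $p^{i+1}$, with $\varphi_0\in W^{D/p}$. Then $\sigma(\varphi_0)-a\varphi_0$ lies in $W^D$ and is congruent to $p^i[x-x^p]$. So $\val(x-x^p)\ge-Di$, and $\val x\ge-Di/p$.
\end{proof}

\subsection{First order deformations}
Let $\fa^\perp\subset(\Lie J_b)^*$ be the annihilator of $\fa$. We regard its elements as Frobenius-invariant vectors of $\breve\fg^*$.

\begin{Prop}\label{Prop:First}
Let $(g,\gamma)\in\mathcal S$.
\begin{enumerate}
\item For every $\xi\in\fa^\perp$, the vector $\gamma\xi$ is integral.
\item Let $v\in\breve V$ span a $\Pi$-stable sub-isocrystal, and suppose that $\gamma'v$ is integral for all $(g',\gamma')\in\mathcal S$. Then the $\bL$-span of $\gamma v$ and $\gamma\fu v$ is rational.
\end{enumerate}
\end{Prop}
\begin{proof}
Hahn series have countable support, so $g$ and $\gamma$ are defined over $K_0=k((t^\Lambda))$ for a countable $\mathbb Q$-subspace $\Lambda\supset\mathbb Q$ of $\mathbb R$. Choose $\epsilon>0$ outside $\Lambda$, put $z=t^\epsilon$, and let $K\subset\bK$ be the monomial field over $K_0$ generated by $z$. Let $\pi_i:\bL\to\bL$ keep the terms with exponent in $p^i\epsilon+\Lambda$. These maps are $W(K_0)$-linear, they preserve integrality, and $\pi_{i+1}\sigma=\sigma\pi_i$.

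Fix $X\in\Lie\mathcal G$, and put $X'=\Ad(\gamma^{-1})X$ and $\phi=\Ad(b)\circ\sigma$. We write $O(p^r)$ for a term divisible by $p^{r-c}$, with $c$ independent of $r$.

\textbf{Step 1: The deformation.} Let $\cK_r\subset\cK$ be the kernel of reduction modulo $p^r$. By the Dieudonn\'e--Manin theorem there is a constant $c$ such that $(1-\phi)(p^{-c}\Lie\mathcal G)\supset\Lie\mathcal G$ over the Witt vectors of any algebraically closed field. By successive approximation, for large $r$ every geometric point of $\cK_rb$ has the form $\delta b\sigma(\delta)^{-1}$ with $\delta\in\cK_{r-c}$.

Choose a rational number $0<\epsilon'<\epsilon$, and consider $\exp(p^r[t^{\epsilon'}\zeta]X)g\in\mathcal T_x(A)$ over the disc $A=K_0\langle\zeta^{1/p^\infty}\rangle$. It defines a map $\spec A\to C_x$. The trivialisations lying in $\gamma\cK_{r-c}$ form a subtorsor of the Igusa variety over $\spec A$. Its component through the point $\gamma$ above $\zeta=0$ surjects onto $\spec A$ and maps to $\widetilde Z$. Specialising $\zeta$ to $t^{\epsilon-\epsilon'}\in K$, we get a pair
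\[
(g_r,\gamma_r)=\bigl(\exp(p^r[z]X)g,\ \gamma\exp(p^rY_r)\bigr)\in\mathcal S,
\]
where $Y_r$ is defined over $\overline K\subset\bK$ and is $p$-adically bounded independently of $r$. The equation $g_r=\gamma_rb\sigma(\gamma_r)^{-1}$ gives
\begin{equation}\label{Eq:Linear}
(1-\phi)Y_r=[z]X'+O(p^r).
\end{equation}
For $s\in\operatorname{Gal}(\overline K/K)$ we have $\gamma_r^{-1}s(\gamma_r)\in\Pi$. Taking logarithms gives $s(Y_r)-Y_r\in\fa+O(p^r)$.

\textbf{Step 2: Slope zero.} Let $\xi\in\fa^\perp$, put $y=\xi(Y_r)$, and compute modulo $O(p^r)$. Then $y$ is Galois invariant, so it is defined over $K$. Hence $\pi_iy\to0$ in the $[t]$-adic topology as $|i|\to\infty$. By \eqref{Eq:Linear},
\[
\pi_iy=\sigma\pi_{i-1}y\quad(i\ne0),\qquad\pi_0y-\sigma\pi_{-1}y=[z]\xi(X').
\]
As in Lemma \ref{Lem:AS}, it follows that $\pi_{-1}y=0$ and that $[z]\xi(X')$ has only positive exponents. Letting $r\to\infty$ and then $\epsilon\to0$, we find that $(\gamma\xi)(X)=\xi(X')$ is integral. This proves (1).

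\textbf{Step 3: The other slopes.} On positive slopes $1-\phi$ has the bounded inverse $\sum_{i\ge0}\phi^i$, and on negative slopes it has the bounded inverse $-\sum_{i\ge1}\phi^{-i}$. Let $X'_-$ be the component of $X'$ in $\fu\otimes\bL$. By \eqref{Eq:Linear} and Step 2,
\[
D_r:=-\phi(\pi_{-1}Y_r)\in[z]X'_-+\fa\otimes\bL+O(p^r).
\]
Both $\gamma_rv$ and $\gamma v$ are integral, so $\gamma Y_rv$ is integral up to $O(p^r)$. Applying $\pi_{-1}$ and then $g\sigma$, we find the same for $\gamma D_rv$. Since $\fa$ preserves the line through $v$, we have
\[
\gamma D_rv\wedge\gamma v=[z]\,\gamma X'_-v\wedge\gamma v+O(p^r).
\]
Letting $r\to\infty$ shows that $[z]\,\gamma X'_-v\wedge\gamma v$ is integral. So $\gamma v$ and $\gamma X'_-v$ span a rational subspace. As $X$ varies, the $X'_-$ span $\fu\otimes\bL$, and (2) follows.
\end{proof}

\begin{Cor}\label{Cor:Lower}
The Lie algebra $\fa\otimes\bE$ contains an $M(\bE)$-conjugate of $\fh\cap\fm$.
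\end{Cor}
\begin{proof}
We may assume that $\fa^\perp\ne0$. Define $\Pi$-stable sub-isocrystals of $\breve\fg^*$ by $\cV_0=\fa^\perp\otimes\qpbr$ and $\cV_{i+1}=\cV_i+\fu\cV_i$. We claim that $\gamma\cV_i$ spans a rational subspace for all $(g,\gamma)\in\mathcal S$.

For $i=0$ this is Proposition \ref{Prop:First}(1). Assume it for $i$, put $d=\dim\cV_i$, and let $v$ span $\bigwedge^d\cV_i$. By Lemma \ref{Lem:Line}, Proposition \ref{Prop:First}(2) applies to $v$. The smallest subspace whose $d$-th exterior power contains $v$ and $\fu v$ is $\cV_{i+1}$. Forming this subspace commutes with field extensions, so the claim holds for $i+1$.

Let $\cV$ be the union of the $\cV_i$, and fix $(g,\gamma)\in\mathcal S$. A basis vector $v$ of $\det\cV$ is killed by $\fu$, and $\gamma v$ is integral by Lemma \ref{Lem:Line}. By Lemma \ref{Lem:Rigid} with $B=\cO$, the group $Q'_\gamma$ fixes $v$, so it stabilises $\cV\otimes\bE$. The annihilator of $\cV$ in $\Lie Q'_\gamma$ is therefore an ideal. It contains $\fu$, because $\cV$ has non-positive slopes. By Lemma \ref{Lem:Q}(1) it is all of $\Lie Q'_\gamma$. Since $\fa^\perp\subset\cV$, we conclude that $\Lie Q'_\gamma\cap\fm\subset\fa\otimes\bE$.
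\end{proof}

\section{Main theorems}\label{Sec:Main}
We now combine the preceding sections.

\begin{proof}[Proof of Theorem \ref{Thm:A}]
We may take $b_x=\dot\tau$ and $b=\dot w=\dot s_1\cdots\dot s_n\dot\tau$, where $w$ is $\sigma$-straight and the expression is reduced. A straight element has length zero on exactly those factors where it is basic. So we can choose the $\dot s_j$ in $G^\natural$. If $n=0$ there is nothing to prove. Otherwise Section \ref{Sec:Straight} applies to the element $s_1\cdots s_n$ and the inner form of $G^\natural$ with Frobenius $\sigma'$. Its automorphism $F$ is $\Ad(b)\circ\sigma$. Let $I^\natural\subset\cK^\natural$ be the parahoric groups of $G^\natural$ that correspond to $I\subset\cK$.

\textbf{Step 1: Parametrising the branches.} Put $H_I=H\cap I(k)$ and $Y=\Ig_x/H_I$. This is a finite \'etale cover of $C_x$. Let $\widetilde P_j\subset LG$ be the parahoric group of type $s_j$, and define
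\[
\cE=\cK\times\widetilde P_1\times\dots\times\widetilde P_n,\qquad
m(\kappa,g_1,\dots,g_n)=\kappa g_1\cdots g_n\dot\tau\sigma(\kappa)^{-1}.
\]
Let $\cE^\circ$ be the open subset where no $g_j$ lies in $I$. Over $\cE^\circ$, the $\gamma\in I$ with $g_1\cdots g_n\dot\tau=\gamma b\sigma(\gamma)^{-1}$ form an $H_I$-torsor, and $\kappa\gamma$ trivialises the shtuka given by $m$. Suppose that $e\in\cE(A^+)$ and that $m(e)$ is close to $\dot\tau$. By Proposition \ref{Prop:Versal}, the point $e$ then defines a map to $Y$ from the inverse image of $\cE^\circ$ in $\spec A$.

The fibre $\cF=m^{-1}(\dot\tau)$ is an $I^n$-torsor over $X_{(s_1,\dots,s_n)}$, via $\mathbf b_j=\kappa g_1\cdots g_jI$. Let $\spec B$ be an irreducible component of $\cF$, with universal point $e_B$. Apply the above to $e_B\varepsilon\in\cE(A_B^+)$, with $\varepsilon$ as in Section \ref{Sec:Generic}. Since $A_B$ is a domain, all points of $\cE(\cO_K)\cap\cE^\circ(K)$ that are close to a $k$-point of $\spec B$ map to one connected component of $Y$. Such points exist close to any $e_0\in\cF(k)$, because $\cE^\circ$ is dense.

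Thus each $e_0\in\cF(k)$ determines a component $Y(e_0)$ of $Y$, which depends only on the connected component of $\cF$ containing $e_0$. Taking $e_0=1$ shows that $C_x$ is non-empty, so $x$ lies in the closure of $C$.

\textbf{Step 2: Every component of $Y$ has the form $Y(e_0)$.} The component has a $\bK$-point lying over a continuous map $\widehat{\cO}_x\to\cO$. By Proposition \ref{Prop:Versal}, this point is given by some $g\in\mathcal T_x(\bK)$ and a flag $\kappa I$ with $\kappa^{-1}g\sigma(\kappa)\in I\dot wI$. Write this last element as $g_1\cdots g_n\dot\tau$. The varieties $\cK/I$ and $\widetilde P_j/I$ are proper. By Section \ref{Sec:Generic} we can therefore choose $\kappa,g_1,\dots,g_{n-1}$, one after the other, to be $\cO$-points that are close to $k$-points.

Then $g_n$ lies in $LG(\cO)\cap\widetilde P_n(\bK)=\widetilde P_n(\cO)$. It is close to its reduction as a point of $LG$. It is also close to it as a point of $\widetilde P_n$, because $W(\cO)/[\varpi]$ has no $p$-torsion. So $(\kappa,g_1,\dots,g_n)$ is close to a point $e_0\in\cF(k)$.

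\textbf{Step 3: The lower bound.} By Lemma \ref{Lem:Gallery} and Lang's theorem for $(I,\sigma')$, every connected component of $\cF$ contains a point $e_0=(\kappa,1,\dots,1)$. Let $\varepsilon$ now be the point of $\cD$ from Section \ref{Sec:Straight}. The image of $(\kappa,\varepsilon)$ in $\cE$ defines a map $\mathcal U\to Y(e_0)$. The pullback of $\Ig_x\to Y$ along it is the pushout of the torsor in Theorem \ref{Thm:Demazure}. So the monodromy group of every component of $Y$ contains the image of $I^\natural(k)^F$. This image is normal in $H_I$, and therefore acts trivially on $\pi_0(\Ig_x)$.

Let $M^\natural\subset G^\natural$ be the centraliser of $\nu_b$. The intersection of $\cK^\natural$ with $M^\natural$ is a parahoric subgroup of $M^\natural$ \cite[Lemma 4.1.1]{HRo}. It contains the $F$-stable Iwahori subgroup cut out by $I^\natural$, so the intersection of its $F$-translates is an $F$-stable parahoric subgroup. Hence $\cK^\natural(k)^F$ surjects onto a finite reductive group, and $I^\natural(k)^F$ is the inverse image of a Borel subgroup. A subgroup containing a Borel subgroup is its own normaliser, so the normal closure of $I^\natural(k)^F$ is $\cK^\natural(k)^F$. The image of the latter is $H^\natural$. Thus $H^\natural$ acts trivially on $\pi_0(\Ig_x)$, which means that $H^\natural\subset\Pi_Z$ for every $Z$.

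\textbf{Step 4: The upper bound.} Let $R$ be the perfection of the normalisation of the closure of $Z$, and let $g\in LG(R)$ represent the shtuka. Choose a $z$-extension $\widetilde G\to G$, with parahoric group $\widetilde{\cK}$. The map $L\widetilde G/\widetilde{\cK}\to LG/\cK$ is surjective and is an isomorphism on each connected component. The map $\widetilde{\cK}\to\cK$ is a torsor for the positive loop group of the connected N\'eron model of an induced torus. Since $R$ is strictly henselian, $g$ lifts to $\tilde g\in L\widetilde G(R)$.

The image of $\tilde g$ in $\widetilde G/G^\natural$ is basic at the generic point, so its class is constant on $\spec R$ \cite{RR}. The associated pro-\'etale torsor of Section \ref{Sec:Leaves} is trivial, again because $R$ is strictly henselian. Hence the monodromy of $\tilde g$ at the generic point lies in $J_b^\natural(\qp)$. As $Z$ is normal, it follows that $\Pi_Z\subset H^\natural$.
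\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:Global}]
The map $\pi_0(C)\to\pi_0(\Sh)$ is bijective \cite[Theorem 4]{vH}, and $H/H'=G^{\mathrm{ab}}(\zp)$ \cite[Sections 2.5--2.6]{vHX}. So we must show that each component of $C$ has monodromy group $H'$. This group lies in $H'$ by \cite[Corollary 3.4.1]{vHX}.

Minimal points exist \cite[Section 8.2]{MY}, and the prime-to-$p$ Hecke action on the components of $\Sh$ is transitive \cite[Section 6.2]{vHX}. So every component of $\Sh$ contains a minimal point, and by Theorem \ref{Thm:A} the monodromy group contains $H^\natural$. Now $H'$ is the product of $H^\natural$ and of compact subgroups of the factors of $J_b^{\mathrm{der}}$ on which $b$ is basic. These factors are non-compact by assumption, so they act trivially on $\pi_0(\Ig)$ by \cite[Proposition 3.4.4]{vHX}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:B}]
By Corollaries \ref{Cor:Upper} and \ref{Cor:Lower}, the Lie algebra $\fa\otimes\bE$ lies between two $M(\bE)$-conjugates of $\fh\cap\fm$. They have the same dimension, so it equals both. Moreover $\Pi_Z\subset J_b'(\qp)$, since $Q'\subset G^{\mathrm{der}}_{\bE}$. If $\Sigma$ contains all simple roots, then $Q'=G^{\mathrm{der}}_{\bE}$, and $\Pi_Z$ is open in $J_b'(\qp)$. Otherwise $Q'$ contains no maximal torus of $G^{\mathrm{der}}_{\bE}$, so $\Pi_Z$ has smaller dimension than $J_b'$.
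\end{proof}

\subsection{A basic point with smaller monodromy}\label{Sec:Example}
Consider the Siegel threefold with Iwahori level at a prime $p>2$. Let $s_0,s_1,s_2$ be the simple affine reflections, numbered so that $\tau$ exchanges $s_0$ and $s_2$. The admissible element $w=s_0s_2s_1\tau$ is a translation, so its Kottwitz--Rapoport stratum $C$ is a distinguished leaf. The group $H^\natural$ is an Iwahori subgroup of $\mathrm{GL}_2(\qp)$, and it has the non-cyclic quotient $(\mathbb F_p^\times)^2$.

The stratum of $s_0s_2\tau$ is a divisor in the closure of $C$, and it is supersingular \cite{GY}. Let $x$ be one of its points. By the local model diagram and the normality of Schubert varieties, both the closure of $C$ and its boundary are smooth at $x$. So $Z=C_x$ is connected, and every finite quotient of $\pi_1^{\text{\'et}}(Z)$ of order prime to $p$ is cyclic. Hence $\Pi_Z\ne H^\natural$, although $\Pi_Z$ is open in $H^\natural$ by Theorem \ref{Thm:B}. We do not know a general formula for the index at such points.

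\begin{thebibliography}{99}
\bibitem{AN} J. Achter and P. Norman, \emph{Local monodromy of $p$-divisible groups}, Trans. Amer. Math. Soc. 362 (2010).
\bibitem{An} J. Ansch\"utz, \emph{Extending torsors on the punctured $\operatorname{Spec}(A_{\mathrm{inf}})$}, J. Reine Angew. Math. 783 (2022).
\bibitem{Bh} T. Bhatnagar, \emph{Local monodromy of unit root F-isocrystals from Shimura varieties}, arXiv:2607.10054.
\bibitem{BS} B. Bhatt and P. Scholze, \emph{Projectivity of the Witt vector affine Grassmannian}, Invent. Math. 209 (2017).
\bibitem{BR} C. Bonnaf\'e and R. Rouquier, \emph{Compactification des vari\'et\'es de Deligne--Lusztig}, Ann. Inst. Fourier 59 (2009).
\bibitem{BT} F. Bruhat and J. Tits, \emph{Groupes r\'eductifs sur un corps local II}, Publ. Math. IH\'ES 60 (1984).
\bibitem{Ch1} C.-L. Chai, \emph{Local monodromy for deformations of one dimensional formal groups}, J. Reine Angew. Math. 524 (2000).
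\bibitem{Ch2} C.-L. Chai, \emph{Local monodromy of Hilbert modular varieties}, preprint (2008).
\bibitem{CO} C.-L. Chai and F. Oort, \emph{Monodromy and irreducibility of leaves}, Ann. of Math. 173 (2011).
\bibitem{DA} M. D'Addezio, \emph{Parabolicity conjecture of $F$-isocrystals}, Ann. of Math. 198 (2023).
\bibitem{DHKZ} P. Daniels, P. van Hoften, D. Kim and M. Zhang, \emph{On a conjecture of Pappas and Rapoport}, arXiv:2403.19771.
\bibitem{DY} P. Daniels and A. Youcis, \emph{Canonical integral models of Shimura varieties of abelian type}, arXiv:2402.05727.
\bibitem{Ek} T. Ekedahl, \emph{The action of monodromy on torsion points of Jacobians}, in: Arithmetic algebraic geometry (Texel, 1989), Birkh\"auser (1991).
\bibitem{FS} L. Fargues and P. Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.
\bibitem{Gl} I. Gleason, \emph{On the geometric connected components of moduli spaces of $p$-adic shtukas and local Shimura varieties}, arXiv:2107.03579.
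\bibitem{GY} U. G\"ortz and C.-F. Yu, \emph{Supersingular Kottwitz--Rapoport strata and Deligne--Lusztig varieties}, J. Inst. Math. Jussieu 9 (2010).
\bibitem{Gr} B. Gross, \emph{Ramification in $p$-adic Lie extensions}, Ast\'erisque 65 (1979).
\bibitem{SGA} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental (SGA 1)}, Lecture Notes in Math. 224 (1971).
\bibitem{Ha} B. Haastert, \emph{Die Quasiaffinit\"at der Deligne--Lusztig-Variet\"aten}, J. Algebra 102 (1986).
\bibitem{HRo} T. Haines and S. Rostami, \emph{The Satake isomorphism for special maximal parahoric Hecke algebras}, Represent. Theory 14 (2010).
\bibitem{HK} P. Hamacher and W. Kim, \emph{$l$-adic \'etale cohomology of Shimura varieties of Hodge type with non-trivial coefficients}, Math. Ann. 375 (2019).
\bibitem{He1} X. He, \emph{Minimal length elements in some double cosets of Coxeter groups}, Adv. Math. 215 (2007).
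\bibitem{He2} X. He, \emph{Geometric and homological properties of affine Deligne--Lusztig varieties}, Ann. of Math. 179 (2014).
\bibitem{HR} X. He and M. Rapoport, \emph{Stratifications in the reduction of Shimura varieties}, Manuscripta Math. 152 (2017).
\bibitem{vH} P. van Hoften, \emph{Mod $p$ points on Shimura varieties of parahoric level}, Forum Math. Pi 12 (2024).
\bibitem{vHX} P. van Hoften and L. X. Xiao, \emph{Monodromy and irreducibility of Igusa varieties}, arXiv:2102.09870.
\bibitem{Ig} J. Igusa, \emph{On the algebraic theory of elliptic modular functions}, J. Math. Soc. Japan 20 (1968).
\bibitem{dJ} A. J. de Jong, \emph{Homomorphisms of Barsotti--Tate groups and crystals in positive characteristic}, Invent. Math. 134 (1998).
\bibitem{KP} T. Kaletha and G. Prasad, \emph{Bruhat--Tits theory: a new approach}, Cambridge University Press (2023).
\bibitem{Ka} N. Katz, \emph{Slope filtration of $F$-crystals}, Ast\'erisque 63 (1979).
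\bibitem{KS} A. Kret and S. W. Shin, \emph{$H^0$ of Igusa varieties via automorphic forms}, J. \'Ec. polytech. Math. 10 (2023).
\bibitem{La} E. Lau, \emph{Tate modules of universal $p$-divisible groups}, Compos. Math. 146 (2010).
\bibitem{MY} K. Madapusi and A. Youcis, \emph{On canonicity for integral models of Shimura varieties with hyperspecial level}, arXiv:2604.06442.
\bibitem{PR1} G. Pappas and M. Rapoport, \emph{$p$-adic shtukas and the theory of global and local Shimura varieties}, Camb. J. Math. 12 (2024).
\bibitem{PR2} G. Pappas and M. Rapoport, \emph{On integral local Shimura varieties}, arXiv:2204.02829.
\bibitem{RR} M. Rapoport and M. Richartz, \emph{On the classification and specialization of $F$-isocrystals with additional structure}, Compositio Math. 103 (1996).
\bibitem{Re} D. Rees, \emph{Izumi's theorem}, in: Commutative algebra (Berkeley, 1987), Springer (1989).
\bibitem{SW} P. Scholze and J. Weinstein, \emph{Berkeley lectures on $p$-adic geometry}, Ann. of Math. Stud. 207 (2020).
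\bibitem{St} M. Strauch, \emph{Galois actions on torsion points of one-dimensional formal modules}, J. Number Theory 130 (2010).
\bibitem{Ti} Y. Tian, \emph{$p$-adic monodromy of the universal deformation of a HW-cyclic Barsotti--Tate group}, Doc. Math. 14 (2009).
\end{thebibliography}
\end{document}
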